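\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\Alc}{\mathfrak A}
\newcommand{\bA}{\mathbf A}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bnu}{\boldsymbol\nu}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\numberwithin{equation}{section}

\begin{document}

\title[Quantum analytic Langlands correspondence on $\mathbb P^1$]{Quantum analytic Langlands correspondence on $\mathbb P^1$ and complex quantum groups}
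\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gaiotto and Teschner proposed to deform the analytic Langlands correspondence by replacing the spectral problem for the Gaudin hamiltonians with the Knizhnik--Zamolodchikov equations at imaginary level. We solve the deformed problem in genus zero for every complex simple group $G$. Namely, we consider square integrable solutions whose parameter at infinity ranges over the fundamental alcove. We identify the Hilbert space of such solutions, together with its braid group action, with the spherical part of a tensor product of principal series representations of the complex quantum group $G_q$. This is a Drinfeld--Kohno theorem for unitary principal series.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The analytic Langlands program of Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2} concerns the joint spectrum of Hecke operators and quantum Hitchin hamiltonians on half-densities on the moduli space of $G$-bundles. In \cite{EFK3} they treated $G=PGL_2$ and $\mathbb P^1$ with parabolic points $t_j$, where the Hitchin hamiltonians are the Gaudin operators $G_j$. Over $\C$ they embedded the spectrum into the set of opers with real monodromy. For later progress see \cite{AT} on the genus zero correspondence and \cite{P} on compactness in any genus.

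Gaiotto and Teschner \cite{GT1,GT2} proposed a one-parameter deformation of this theory, the {\bf quantum analytic Langlands correspondence}. In it the eigenvalue equations are replaced by the Knizhnik--Zamolodchikov (KZ) equations
\begin{equation}\label{KZintro}
\kappa\,\partial_{t_j}\Psi=G_j\Psi,\qquad \kappa\,\partial_{\bar t_j}\Psi=\overline G_j\Psi,\qquad \kappa=(i\hbar)^{-1},\quad \hbar>0,
\end{equation}
and the original problem is the limit $\kappa\to0$. Square integrable solutions of \eqref{KZintro} are the states in Witten's quantization of Chern--Simons theory with complex gauge group \cite{W}. Gaiotto and Teschner predicted that the space of states has a purely topological description. In particular, it should contain a single-valued solution whose squared norm is the Schur index. The skein algebra should generate a dense subspace from this solution, compatibly with the mapping class group.

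For finite dimensional representations, the topological description of the KZ equations is the Drinfeld--Kohno theorem \cite{Ko,Dr,KL}. Its proof does not apply here, since \eqref{KZintro} is a system of time-dependent Schr\"odinger equations with unbounded non-elliptic hamiltonians. To our knowledge, the monodromy had not been rigorously determined even for $SL_2$ and four points.

In this paper we obtain the topological description in genus zero for every simple $G$. Attach spherical unitary principal series representations $\pi_{\nu_j}$ to the points $t_1,\dots,t_n$, where $n\ge3$. Let $K\subset G$ be a maximal compact subgroup. Then
$$
(\pi_{\nu_1}\otimes\dots\otimes\pi_{\nu_n})^K=\int^\oplus\HH_\nu\,d\nu,
$$
where $\HH_\nu$ is the space of twisted half-densities on the moduli space of bundles with parabolic structures at $t_1,\dots,t_n,\infty$, and $\nu$ is the twisting parameter at $\infty$. Let $\HH^{\rm alc}$ be the part of this integral over the alcove $\hbar(\theta,\nu)<1$, where $\theta$ is the highest root. Put $q=e^{-\pi\hbar}$. Let $P_j$ be the spherical principal series representation of the complex quantum group $G_q$ with parameter $q^{2i\nu_j}$. Our main result (Theorem \ref{main}) says that \eqref{KZintro} has a unique solution for every initial value in $\HH^{\rm alc}$, and that there is a unitary isomorphism
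\begin{equation}\label{mainiso}
\{\text{solutions of \eqref{KZintro} with values in }\HH^{\rm alc}\}\ \cong\ (P_1\otimes\dots\otimes P_n)^{K_q}
\end{equation}
which takes the monodromy to the $R$-matrix representation of the braid group.

Thus for almost every $\nu$ in the alcove, $\HH_\nu$ is a multiplicity space for $G_q$ (Corollary \ref{fibers}). The predicted single-valued solution, its norm, and the completeness of the solutions labeled by skeins follow as well (Corollary \ref{schur}). For $G=SL_2$, $G_q$ is the quantum Lorentz group of \cite{PW}, which underlies the combinatorial quantization of complex Chern--Simons theory in \cite{BNR}.

The argument proceeds as follows.

After the preliminaries (Section \ref{prelim}), we study the KZ equations on a half-plane, where each point also interacts with the mirror images of all the points (Section \ref{half}). The Gaudin algebra then contains an {\it elliptic} operator. This gives unitary parallel transport and controls it as the points approach the boundary. We deduce a Drinfeld--Kohno theorem on the half-plane for arbitrary unitary representations of $G$ (Theorem \ref{halfDK}).

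In Section \ref{scat} we recover $\mathbb P^1$ by shrinking the configuration to an interior point. This is a scattering problem for a particle on $G/K$ which is reflected by receding walls. Informally, the particle ends up slower than the walls, and this is the origin of the alcove. We prove that the wave operator exists on the whole Hilbert space (Subsection \ref{wave}) and has image $\HH^{\rm alc}$ (Subsection \ref{image}). In Section \ref{sphere} we show that it produces exactly the solutions of \eqref{KZintro}. Two standard analytic lemmas are proved in the appendix.

Several ingredients come from earlier work. Mirror images are Cardy's device in boundary conformal field theory \cite{Ca}, and our boundary condition corresponds to the quaternionic ovals of \cite{GW,EFK4}. The link between half-plane configurations and the Drinfeld center is explained in \cite{I}. Unitary representations of $G$ and $G_q$ were compared by other methods in \cite{Ar}. The scattering argument uses Kato's notion of smoothness \cite{Ka}.

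We do not prove everything conjectured in \cite{GT1,GT2}. Higher genus is not treated. Our statements about a single space $\HH_\nu$ hold for almost every $\nu$ in the alcove, so they do not cover the untwisted space $\nu=0$ of \cite{EFK3}. Finally, we define the skein action and the single-valued solution through \eqref{mainiso}, and we do not compare them with their definitions in conformal field theory.

\section{Preliminaries}\label{prelim}

\subsection{Unitary representations of complex groups}
Let $G$ be a simply connected complex simple Lie group, $K$ a maximal compact subgroup, $T\subset K$ a maximal torus and $W$ the Weyl group. Let $B=T_\C N$ be a Borel subgroup and $\BB=G/B$. Normalize the invariant form on $\g$ so that short roots have squared length $2$, and use it to identify $\fa:=i\operatorname{Lie}T$ with its dual. Let $\fa_+$ be the open dominant chamber, $\theta$ the highest root, and $\rho$ the half-sum of the positive roots. Fix $\hbar>0$ and put
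$$
q=e^{-\pi\hbar},\qquad s(\nu)=q^{2i\nu}=\exp(-2\pi i\hbar\nu)\in T,\qquad \Alc=\{\nu\in\fa_+:\hbar(\theta,\nu)<1\}.
$$
The map $s$ identifies the closure of the {\bf alcove} $\Alc$ with $T/W$.

Let $e_a$ be an orthonormal basis of $i\fk$; repeated indices $a$ are summed. On smooth vectors of a unitary representation $\pi$ of $G$ put
$$
J(X)=\tfrac12(d\pi(X)-i\,d\pi(iX)),\qquad J^a=J(e_a),\qquad \bar J^a=(J^a)^*.
$$
The $J^a$ and the $\bar J^a$ define two commuting actions of $\g$, called holomorphic and antiholomorphic. Their sum is the complexified action of $\fk$. Their Casimir operators are $C=J^aJ^a$ and $\bar C=\bar J^a\bar J^a$. Inner products are linear in the first argument.

The irreducible tempered representations of $G$ are the principal series $\pi_{\mu,\nu}$. Here $\mu$ is an integral weight, $\nu\in\fa$, and the pair is taken modulo $W$. The two infinitesimal characters of $\pi_{\mu,\nu}$ are $\frac\mu2+i\nu$ and $\frac\mu2-i\nu$. A $K$-type occurs in it only if it has $\mu$ as a weight. We write $\pi_\nu=\pi_{0,\nu}$ and denote its unit $K$-fixed vector by $v_\nu$.

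If $\Pi$ is tempered, a $W$-invariant function $m$ on $\fa$ defines an operator $m(\bnu)$ on $\Pi^K$. For example, on $\Pi^K$ we have
$$
H_0:=J^a\bar J^a=-C=-\bar C=|\bnu|^2+|\rho|^2.
$$
A {\bf Paley--Wiener function} is the Fourier transform of an element of $C_c^\infty(\fa)$. The $W$-invariant ones are exactly the spherical transforms $\widehat h$ of functions $h\in C_c^\infty(K\backslash G/K)$, and $\widehat h(\bnu)=\Pi(h)$; see \cite{He}. For any function $m$ on $\fa$ put $m^W=\sum_{w\in W}m\circ w$.

\subsection{The KZ equations}\label{KZ}
Fix $n\ge3$ and $\nu_1,\dots,\nu_n\in\fa$. Put
$$
\Pi=\pi_{\nu_1}\otimes\dots\otimes\pi_{\nu_n},\qquad \HH=\Pi^K.
$$
Thus $\Pi$ consists of twisted half-densities on $\BB^n$. A vector of $\Pi$ will be called {\bf smooth} if it is smooth for $G^n$. Operators without a subscript, such as $C$ and $m(\bnu)$, refer to the diagonal action of $G$.

A generic triple of flags has a normal form under the adjoint group $G_{\rm ad}$, with trivial stabilizer. So $\BB^n$ has an invariant Zariski open subset $U\cong G_{\rm ad}\times U/G$. Hence $\Pi$ is a multiple of $L^2(G_{\rm ad})$, and the Plancherel theorem for $G/K$ gives
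$$
\HH=\int^\oplus_{\fa_+}\HH_\nu\,d\nu.
$$
Here $\HH_\nu$ is the space of square integrable twisted half-densities on $(U\times\BB)/G=U/B$. This variety is birational to the moduli space of $G$-bundles on $\mathbb P^1$ with parabolic structures at $n+1$ points. Put $\HH^{\rm alc}=\int^\oplus_\Alc\HH_\nu\,d\nu$.

Let $\Omega_{jl}=J_j^aJ_l^a$ and $\Omega_{\bar j\bar l}=\bar J_j^a\bar J_l^a$. On the space $\Conf_n(\C)$ of $n$-tuples of distinct points consider the $1$-form
$$
\omega=\sum_{j<l}\bigl(\Omega_{jl}\,d\log(t_j-t_l)+\Omega_{\bar j\bar l}\,d\log(\bar t_j-\bar t_l)\bigr).
$$
Its values are symmetric operators commuting with the diagonal action of $G$. Equations \eqref{KZintro} read $d\Psi=i\hbar\,\omega\Psi$.

\begin{definition}
A {\bf solution} on an open subset of the universal cover of $\Conf_n(\C)$ is a continuous function $\Psi$ with values in $\HH^{\rm alc}$ such that for every smooth $v\in\HH$ the function $(\Psi,v)$ is $C^1$ and $d(\Psi,v)=i\hbar(\Psi,\omega v)$.
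\end{definition}

\subsection{The complex quantum group}\label{quantum}
We will use the following known results.

(Q1) Let $\mathcal C$ be the category of finite dimensional unitary representations of $K$, with the Drinfeld associator $\Phi(i\hbar\Omega_{12},i\hbar\Omega_{23})$ and the braiding $\check R={\rm flip}\circ q^{\Omega}$. It is unitarily equivalent, as a braided category and preserving highest weights, to the corresponding category for the compact quantum group $K_q$ (\cite{Dr,KL,NT}). We identify the two categories and allow Hilbert direct sums.

(Q2) The {\bf complex quantum group} $G_q$ is the Drinfeld double of $K_q$. A unitary representation of $G_q$ is the same as a unitary representation $Z$ of $K_q$ with a {\bf unitary half-braiding} (see \cite{NY} and \cite[Section 5]{DeR}). This is a natural family of unitary morphisms $c_V:V\otimes Z\to Z\otimes V$, $V\in\mathcal C$, with
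$$
c_{V\otimes V'}=(c_V\otimes1)(1\otimes c_{V'}),
$$
associators being understood. The half-braiding of $Z\otimes Z'$ is $(1\otimes c'_V)(c_V\otimes1)$. The {\bf $R$-matrix} $Z\otimes Z'\to Z'\otimes Z$ is $c'_Z$.

(Q3) Let $p$ be the projection of $Z$ onto its $K_q$-invariants. For irreducible $V$ define the {\bf loop operator} $\Theta_V$ on $pZ$ by
$$
(p\otimes1)c_V(y\otimes\xi)=(\dim_qV)^{-1}\,\Theta_V\xi\otimes y,\qquad y\in V,\ \xi\in pZ.
$$
Then $V\mapsto\Theta_V$ is a $*$-representation of the representation ring of $K$ (\cite{DFY,NY}). The numbers $(\Theta_V\xi,\xi)$ determine the representation of $G_q$ generated by $\xi$.

(Q4) For $s\in T$, the spherical principal series representation $P_s$ of $G_q$ is unitary and irreducible, and has the same $K$-types as $L^2(K/T)$. On its unit invariant vector $v_s$ the operator $\Theta_V$ acts by the character value $\chi_V(s)$ (see \cite{VY1} and \cite[Section 3]{VY2}).

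Put $s_j=s(\nu_j)$, $P_j=P_{s_j}$ and
$$
Q=(P_1\otimes\dots\otimes P_n)^{K_q}.
$$
Let $P_j^{\rm fin}$ be the space of $K_q$-finite vectors. The invariants of the algebraic tensor product of the $P_j^{\rm fin}$ form a dense subspace $Q^{\rm fin}\subset Q$.

\begin{lemma}\label{ac}
The map $\chi_V\mapsto\Theta_V$ extends to a representation $g\mapsto g(\mathbf s)$ of $C(T/W)$ on $Q$. Its spectral measure is absolutely continuous.
\end{lemma}

\begin{proof}
Work with $K_q$, so that the associator is trivial, and write $c_V={\rm flip}\circ X_V$. The matrix entries of all the $X_V$ span a $*$-algebra of operators on $P_s$. Applied to $v_s$ they span a $K_q$-stable subspace. It is dense by irreducibility, so it equals $P_s^{\rm fin}$.

Let $X_V(y,y')\in\operatorname{End}V$ be the matrix coefficient of $X_V$ between $y,y'\in P_s^{\rm fin}$. It is a linear combination of blocks of $X_{V'\otimes V\otimes V''}(v_s,v_s)$, where $V',V''$ and the coefficients do not depend on $V$. On a constituent $E$ of $V'\otimes V\otimes V''$ this operator is the scalar $\chi_E(s)/\dim_qE$. The highest weights of $E$ and $V$ are at a bounded distance. Hence
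$$
\norm{X_V(y,y')}\le{\rm const}\cdot\dim V/\dim_qV.
$$
For $\xi\in Q^{\rm fin}$ this gives $|(\Theta_V\xi,\xi)|\le{\rm const}\cdot(\dim V)^n(\dim_qV)^{1-n}$, which decays exponentially in the highest weight. So $I_\xi=\sum_V(\Theta_V\xi,\xi)\overline{\chi_V}$ is continuous on $K$, and
\begin{equation}\label{density}
(\Theta_V\xi,\xi)=\int_K\chi_V(s)I_\xi(s)\,ds.
\end{equation}
The joint spectral measure of $\xi$ has compact support in $T_\C/W$. By the Stone--Weierstrass theorem it is determined by these moments, so it is the image of $I_\xi\,ds$.
\end{proof}

\section{The KZ equations on the half-plane}\label{half}

\subsection{Parallel transport}
In this section $\pi_1,\dots,\pi_n$ are arbitrary unitary representations of $G$, and $n$ is arbitrary. We place them at distinct points $z_1,\dots,z_n$ of the upper half-plane $\mathbb H$. We also place unitary representations $V_1,\dots,V_r$ of $K$ at real points $x_1<\dots<x_r$. The tensor product $E$ of all these spaces is a representation of $\Gamma=G^n\times K^r$.

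Consider $2n+r$ labels $p$, each with a position $z_p$ and operators $J_p^a$. They are $(z_j,J_j^a)$, the mirror images $(\bar z_j,\bar J^a_j)$, and the points $x_l$ with the action of $e_a$ on $V_l$. Put $\Omega_{pp'}=J_p^aJ_{p'}^a$, $C_p=J_p^aJ_p^a$ and
$$
\omega^{\mathbb H}=\sum_{p<p'}\Omega_{pp'}\,d\log(z_p-z_{p'})=\sum_pG_p\,dz_p,\qquad G_p=\sum_{p'\ne p}\frac{\Omega_{pp'}}{z_p-z_{p'}}.
$$
This form is closed, its values are symmetric, and the Gaudin operators $G_p$ commute.

\begin{proposition}\label{transport}
The equation $d\psi=i\hbar\,\omega^{\mathbb H}\psi$ defines a unitary parallel transport on $E$. It preserves smooth vectors, commutes with the diagonal action of $K$, and depends only on the homotopy class of the path.
\end{proposition}

\begin{proof}
For real $x\ne x_l$ put $J^a(x)=\sum_pJ_p^a/(x-z_p)$. The operator
$$
\mathcal S(x):=J^a(x)J^a(x)=\sum_p\frac{C_p}{(x-z_p)^2}+\sum_p\frac{2G_p}{x-z_p}
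$$
commutes with all the $G_p$. Since $x$ is real, $iJ^a(x)$ lies in the real Lie algebra of $\Gamma$. By the Cauchy determinant, these elements span it when $x$ takes $2n+r$ distinct values. The sum $1+\sum_x\mathcal S(x)$ over these values is therefore elliptic, and Lemma \ref{propagator} applies locally along any path.

Now let $\psi$ be transported along a family of paths with parameter $\sigma$ and common initial point. Since $\omega^{\mathbb H}$ is closed and its components commute, $\partial_\sigma\psi-i\hbar\,\omega^{\mathbb H}(\partial_\sigma)\psi$ satisfies the transport equation with zero initial value. Hence it vanishes.
\end{proof}

\subsection{Degenerate configurations}
Consider the compactification \cite[Section 5]{Kon} of the space of configurations modulo $z\mapsto az+b$, where $a>0$ and $b\in\mathbb R$. Remove the closed faces on which interior points collide with each other inside $\mathbb H$. What remains is a manifold with corners $\mathcal X$.

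The corners of $\mathcal X$ correspond to nested families of {\bf clusters}. A cluster $S$ is a set of at least two labels, stable under the mirror symmetry, which shrinks to a real point. Local coordinates at a corner consist of the ratios $\epsilon_S$ of the size of each cluster to the size of the next larger one, together with shape parameters. We count the set of all labels as a cluster, with $\epsilon_S$ equal to its size.

Each difference $z_p-z_{p'}$ is the product of $\prod_{S\ni p,p'}\epsilon_S$ and a smooth nonvanishing function. Thus
$$
\omega^{\mathbb H}=\sum_SR_S\frac{d\epsilon_S}{\epsilon_S}+\omega_{\rm reg},\qquad R_S=\sum_{p<p'\in S}\Omega_{pp'}=\frac12\Bigl(C_S-\sum_{p\in S}C_p\Bigr).
$$
Here $\omega_{\rm reg}$ has smooth coefficients, and $C_S$ is the Casimir operator of $K$ acting diagonally on the factors in $S$. The $R_S$ commute with each other and with the Laplacian of $\Gamma$ for a $K^{n+r}$-invariant metric. So the unitary operators $\epsilon_S^{i\hbar R_S}$ preserve the Sobolev norms.

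For a flat section $\psi$, its {\bf regularized value} is $\widetilde\psi=\prod_S\epsilon_S^{-i\hbar R_S}\psi$. It does not depend on the overall size.

\begin{proposition}\label{corner}
(i) The regularized value extends continuously to the corner, and evaluation at any boundary point is a unitary operator from the space of flat sections onto $E$.

(ii) Along a face $\epsilon_S=0$, transport is the product of the transports for two configurations. One consists of the labels in $S$. In the other, $S$ is replaced by a single real point, carrying the restriction to $K$ of the tensor product of the representations in $S$.
\end{proposition}

\begin{proof}
We need an elliptic operator that commutes with the $G_p$ and is smooth up to the corner. Write $z_j=x_j'+iy_j$, choose generic real constants $c_1,\dots,c_{2n+r}$, and put
$$
\Delta=1+\sum_lC_{V_l}+\sum_{j,k}y_j^2\,\mathcal S(x_j'+c_ky_j).
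$$
Let $S$ be the smallest cluster of the nested family containing $z_j$. The coefficients $y_j/(x_j'+c_ky_j-z_p)$ are smooth near the corner, and those with $p\notin S$ vanish at it. So at the corner, $y_jJ^a(x_j'+c_ky_j)$ is the current of the magnified configuration $S$, in which the subclusters have become real points. In that configuration $z_j$ is an interior point. By the Cauchy determinant, the span of these currents contains the $j$-th copy of $\g$. Hence $\Delta$ is elliptic near the corner.

Let $\psi$ have a smooth initial value. By Lemma \ref{propagator} its Sobolev norms are bounded near the corner. Since
$$
d\widetilde\psi=i\hbar\prod_S\epsilon_S^{-i\hbar R_S}\,\omega_{\rm reg}\psi,
$$
the function $\widetilde\psi$ is Lipschitz in every Sobolev norm. So the limit exists and is isometric in $\psi$. If we prescribe a smooth regularized value $y$ at distance $\epsilon$ from a boundary point, the same estimate shows that the limit is $y+O(\epsilon)$. Thus the image is dense, which proves (i).

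The restriction of $\omega^{\mathbb H}-R_S\,d\epsilon_S/\epsilon_S$ to the face is the sum of the forms of the two configurations. These commute with each other and with $R_S$. Passing to the limit in the equation for $\epsilon_S^{-i\hbar R_S}\psi$ gives (ii).
\end{proof}

The vertices of $\mathcal X$ correspond to bracketed words in the $\pi_j$ and $V_l$. At a vertex we take the size of $\{z_j,\bar z_j\}$ to be $y_j$, and the size of any other cluster to be the distance between its two parts. These are Drinfeld's asymptotic zones. By Proposition \ref{corner}, every homotopy class of paths between vertices defines a unitary operator. An edge that changes the bracketing of three consecutive blocks gives the associator of $\mathcal C$.

\subsection{The monodromy}
Fix $z\in\Conf_n(\mathbb H)$ and $V\in\mathcal C$. Let $\mathcal U(x_+,x_-)$ be the transport of a real point carrying $V$, and put $\Omega=\sum_je_a\otimes(J_j^a+\bar J_j^a)$. By Proposition \ref{corner}, the strong limit
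\begin{equation}\label{halfbr}
c_V(z)={\rm flip}\circ\lim_{x_\pm\to\pm\infty}|x_+|^{-i\hbar\Omega}\,\mathcal U(x_+,x_-)\,|x_-|^{i\hbar\Omega}
\end{equation}
exists and is unitary. For a single representation $\pi$ at $z=i$ we denote it by $c_V^\pi$.

\begin{theorem}\label{halfDK}
(i) The operators $c^\pi_V$ form a unitary half-braiding on $\pi|_K$. Thus they define a unitary representation $F(\pi)$ of $G_q$.

(ii) Evaluation at a vertex identifies the space of flat sections on the universal cover of $\Conf_n(\mathbb H)$ with $F(\pi_1)\otimes\dots\otimes F(\pi_n)$. Under this identification $c_V(z)$ becomes the half-braiding of the tensor product, and the monodromy becomes the $R$-matrix representation.
\end{theorem}

\begin{proof}
(i) Naturality is clear. For one interior point and two real points, $\mathcal X$ is a hexagon with vertices
$$
(VV')\pi,\quad V(V'\pi),\quad V(\pi V'),\quad (V\pi)V',\quad(\pi V)V',\quad\pi(VV').
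$$
By Proposition \ref{corner}(ii), its edges give three associators and the operators $1\otimes c^\pi_{V'}$, $c^\pi_V\otimes1$, $c^\pi_{V\otimes V'}$. Transport around the hexagon is trivial, and this is the required identity.

(ii) By flatness, transport in $z$ intertwines the operators $c_V(z)$. When $z$ is moved to a vertex, the path of $V$ becomes a chain of edges. These give associators and the operators $c_V^{\pi_1},\dots,c_V^{\pi_n}$ in turn. Their product is the half-braiding of the tensor product.

Now change the bracketing so that $\pi_j$ and $\pi_{j+1}$ are bracketed together. The positive half-twist is homotopic to the edge on which $z_j$ has collapsed to the real axis and passes under $z_{j+1}$ from left to right. By Proposition \ref{corner}(ii), transport along it is \eqref{halfbr} with $V=\pi_j|_K$ and $\pi=\pi_{j+1}$. This is the $R$-matrix.
\end{proof}

\subsection{The image of the principal series}

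\begin{proposition}\label{princ}
We have $F(\pi_\nu)\cong P_{s(\nu)}$. For any tempered $\pi$, the operator $\Theta_V$ acts on the invariants of $F(\pi)$ by $\chi_V(s(\bnu))$.
\end{proposition}

\begin{proof}
The equation defining $c_V^\pi$ is
\begin{equation}\label{ode}
\psi'(x)=\frac{i\hbar}{1+x^2}\,e_a\otimes\bigl(x(J^a+\bar J^a)+i(J^a-\bar J^a)\bigr)\psi(x).
\end{equation}
For a Harish-Chandra module it splits into finite dimensional systems, one on each $K$-isotypic component of $V\otimes\pi$. So $c_V^\pi$ and $\Theta_V$ make sense for all Harish-Chandra modules and are compatible with subquotients.

Apply this to the spherical principal series with complex parameter $\lambda=i\nu$, realized on $K/T$. Then $\Theta_V$ is a scalar $f(\lambda)$. The first term of \eqref{ode} does not depend on $\lambda$. The second is integrable in $x$ and affine in $\lambda$. The whole coefficient is skew-Hermitian if $\operatorname{Re}\lambda=0$. Hence $f$ is entire and $|f(\lambda)|\le{\rm const}\cdot e^{c|\operatorname{Re}\lambda|}$.

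Let $\lambda=\Lambda+\rho$ with $\Lambda$ dominant integral. The spherical subquotient is then $V_\Lambda\boxtimes V_\Lambda^*$, and \eqref{ode} is the ordinary KZ equation with $V_\Lambda$ at $i$ and $V_\Lambda^*$ at $-i$. The point $x$ passes below the former and above the latter. Rotating this pair onto the real axis conjugates $c_V$ into $(1\otimes\check R^{-1})(\check R\otimes1)$ by an automorphism of $V_\Lambda\otimes V_\Lambda^*$. So $f(\lambda)$ is the scalar by which a circle labeled $V$ acts on a strand labeled $V_\Lambda$. By the standard formula for the Hopf link, this is $\chi_V(q^{2\lambda})$.

The function $f(\lambda)-\chi_V(q^{2\lambda})$ satisfies the same growth bound and vanishes at all these points. Carlson's theorem, applied in one coordinate at a time, shows that it is zero. By (Q3) and (Q4), the vector $v_\nu$ generates a copy of $P_{s(\nu)}$ in $F(\pi_\nu)$. The two have the same finite $K$-multiplicities, so they are equal. The last statement follows because \eqref{ode} is compatible with direct integrals.
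\end{proof}

\section{Shrinking the configuration}\label{scat}

From now on $\pi_j=\pi_{\nu_j}$ and $n\ge3$. By Theorem \ref{halfDK} and Proposition \ref{princ}, the $K$-invariant flat sections on the half-plane are parametrized by vectors $\xi\in Q$.

\subsection{Energy estimates}\label{energysec}
Let $t$ vary in a compact subset of the universal cover of $\Conf_n(\C)$. Put
$$
u_j=e^{-\tau}t_j,\qquad z_j=i\,\frac{1+u_j}{1-u_j}.
$$
Here $\tau\ge\tau_0\ge1$, with $\tau_0$ so large that $|u_j|\le\frac14$. The constants implied by the sign $\lesssim$ will be independent of $\tau$ and $t$. For $k\ge0$ put $A_k^a=\sum_ju_j^kJ_j^a$ and $\bar A_k^a=(A_k^a)^*$, and define operators on $\Pi$ by
$$
L=\sum_{k\ge1}\frac1kA_k^a\bar A_k^a,\qquad H=H_0-\partial_\tau L=A_0^a\bar A_0^a+2\sum_{k\ge1}A_k^a\bar A_k^a.
$$

We have
$$
z_j-z_l=\frac{2i(u_j-u_l)}{(1-u_j)(1-u_l)},\qquad z_j-\bar z_l=\frac{2i(1-u_j\bar u_l)}{(1-u_j)(1-\bar u_l)}.
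$$
On $\HH$ the sum $\sum_{p'\ne p}\Omega_{pp'}$ is the scalar $-C_p$. Therefore on $\HH$ the form $\omega^{\mathbb H}$ equals
\begin{equation}\label{eta}
\eta=H_0\,d\tau+\omega-dL
\end{equation}
up to the differential of the single-valued real function $\sum_jC_j(\tau+\log|1-u_j|^2)$. We remove the corresponding phase. Then each $\xi\in Q$ gives a solution $\psi_\xi(\tau,t)$ of $d\psi=i\hbar\,\eta\psi$. In particular, $\partial_\tau\psi_\xi=i\hbar H\psi_\xi$. We call $\xi$ {\bf regular} if $\psi_\xi$ takes smooth values. Regular vectors are dense in $Q$.

Let $\bA$ be the column of all $A_k^a,\bar A_k^a$ with $1\le k\le n$. Let $\bJ$ be the column of all $e^{-\tau}J_j^a$ and $e^{-\tau}\bar J_j^a$. Reducing $z^{k-1}$ modulo $\prod_j(z-u_j)$, we see that for every $k\ge1$ the operator $A_k^a$ is a combination of $A_1^a,\dots,A_n^a$ with coefficients $O(2^{-k})$. Since barred and unbarred operators commute, we can write
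\begin{equation}\label{shapes}
H-H_0=\bA^*b\bA,\quad\partial_\tau H=\bA^*b\bA,\quad d_tL=\bA^*b\bJ,\quad d_tH=\bA^*b\bJ,\quad\bA=b\bJ,
\end{equation}
where $b$ stands for various uniformly bounded scalar matrices.

\begin{proposition}\label{energy}
Let $\xi$ be regular and $\psi=\psi_\xi$.

(i) The energy $e=(H\psi,\psi)$ is nonincreasing in $\tau$. Moreover, $\norm{\bA\psi}^2\le e$ and $\int_{\tau_0}^\infty\norm{\bA\psi}^2d\tau<\infty$.

(ii) For a small ball $O$ in the $t$-space, $\int_O\norm{\bJ\psi}^2\,d{\rm vol}(t)\lesssim\tau$.
\end{proposition}

\begin{proof}
The components of $\eta$ commute on $\HH$. So for each component $X$ we have $d(X\psi,\psi)=((dX)\psi,\psi)$. In particular,
$$
\partial_\tau e=-4\sum_{k\ge1}\sum_ak\norm{A_k^a\psi}^2,
$$
which gives (i).

Put $p_j=(\eta(\partial_{t_j})\psi,\psi)$. Since $\eta$ is closed, $\partial_\tau p_j=\partial_{t_j}e$. Also
$$
-\partial_{\bar t_j}p_j=((\partial_{t_j}\partial_{\bar t_j}L)\psi,\psi)\ge e^{-2\tau}\sum_a\norm{J_j^a\psi}^2.
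$$
Let $\chi(t)\ge0$ be a cutoff function equal to $1$ on $O$. The $\tau$-derivative of $-\int\chi\,\partial_{\bar t_j}p_j$ equals $-\int e\,\partial_{t_j}\partial_{\bar t_j}\chi$, and this is bounded by (i). Integration in $\tau$ gives (ii).
\end{proof}

By the Vandermonde determinant, $1+H$ is elliptic for $G^n$. Put $D=1+H/\Lambda$, where $\Lambda$ is a large constant. Then $D^{-1}$ preserves smooth vectors, and on $\HH$ it commutes with $\eta$. The operators $\bA D^{-1/2}$ and $D^{-1/2}\bA$ are uniformly bounded.

\begin{lemma}\label{comm}
Let $\bY$ be $\bA$ or $\bJ$. If $\Lambda$ is large enough, then for all smooth $y\in\Pi$
$$
\norm{D^\sigma\bY D^{-1}y}\le2\norm{D^{\sigma-1}\bY y},\qquad\sigma=0,\tfrac12,1.
$$
\end{lemma}

\begin{proof}
The commutator of $A_k^a$ or $\bar A_k^a$ with $\bY$ is the product of a scalar matrix of size $O(2^{-k})$ and $\bY$. Hence $[H,\bY]=M\bY$, where the entries of $M$ are bounded linear combinations of $1$, $A_0^a$, $\bar A_0^a$ and the entries of $\bA$. Both $M$ and $M^*$ are bounded relative to $(1+H)^{1/2}$. So $\norm{D^{\sigma-1}MD^{-\sigma}}\le c\Lambda^{1/2}$ with $c$ independent of $\Lambda\ge1$. It remains to note that
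$$
D^{\sigma-1}\bY y=(1-\Lambda^{-1}D^{\sigma-1}MD^{-\sigma})\,D^\sigma\bY D^{-1}y.\qedhere
$$
\end{proof}

We fix such a $\Lambda$. We say that $y(\tau)\to y$ {\bf in the mean} if $\int_\tau^{\tau+1}\norm{y(\tau')-y}^2d\tau'\to0$ as $\tau\to\infty$. For example, $\bA\psi_\xi\to0$ in the mean for regular $\xi$.

\subsection{Asymptotics of the loop operators}

\begin{proposition}\label{loop}
For all $\xi\in Q$ and $g\in C(T/W)$, we have $\psi_{g(\mathbf s)\xi}-g(s(\bnu))\psi_\xi\to0$ in the mean.
\end{proposition}

\begin{proof}
By approximation, we may assume that $\xi$ is regular and $g=\chi_V$. We compare $c_V(z)$ with the half-braiding $c_V^\Pi$ of $F(\Pi)$, which is defined by the same equation with every $z_j$ replaced by $i$. Put $\zeta=\frac{x+i}{x-i}$. Then
$$
d_x\log(x-z_j)=d\log(x-i)-\sum_{k\ge1}u_j^k\zeta^{k-1}d\zeta.
$$
So the difference of the coefficients of the two equations, applied to a vector $y$, has norm $\lesssim(1+x^2)^{-1}\norm{\bA y}$.

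Along a solution of \eqref{ode}, the quantity $\norm{\bA y}$ changes by a bounded factor. Indeed, the first term of \eqref{ode} commutes with $\bA^*\bA$, as do the regularizing factors in \eqref{halfbr}. The commutator of the second term with $\bA$ is $O((1+x^2)^{-1})\bA$. Duhamel's formula now gives
$$
\norm{(c_V(z)-c_V^\Pi)y}\lesssim\norm{\bA y}.
$$
Pass to the loop operators, using Theorem \ref{halfDK}(ii) and Proposition \ref{princ}. We get $\norm{\psi_{\Theta_V\xi}-\chi_V(s(\bnu))\psi_\xi}\lesssim\norm{\bA\psi_\xi}$.
\end{proof}

\subsection{Commutation with spectral multipliers}
Let $\mathcal R$ be the set of weights of $\g$, that is, the roots and zero. For smooth $v\in\HH$, the vectors $A_k^av$ have $K$-type $\g$. So only representations $\pi_{\mu,\nu}$ with $\mu\in\mathcal R$ occur in their spectral decomposition.

\begin{lemma}\label{shift}
If $m$ is a $W$-invariant Paley--Wiener function and $v\in\HH$ is smooth, then
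$$
A_k^a\,m(\bnu)v=m(\bnu+\tfrac i2\bmu)\,A_k^av.
$$
Here the multiplier on the right acts on $\pi_{\mu,\nu}$ by $m(\nu+\frac i2\mu)$. The same holds for $J_j^a$, and for the barred operators with $\bnu-\frac i2\bmu$.
\end{lemma}

\begin{proof}
Let $m=\widehat h$. The map $v\mapsto e_a\otimes A_k^av$ is $G$-equivariant, so it intertwines $\Pi(h)$ with the action of $h$ on $(\g\otimes\Pi)^K$. Since $\g$ is a holomorphic representation, the antiholomorphic center acts on $\g\otimes\pi_{\mu,\nu}$ by the character $\frac\mu2-i\nu=-i(\nu+\frac i2\mu)$. This center maps onto the algebra of invariant differential operators on $G/K$. So the matrix coefficients between $K$-fixed vectors of $\g\otimes\pi_{\mu,\nu}$ are multiples of the spherical function with parameter $\nu+\frac i2\mu$. Thus $h$ acts on these vectors by $m(\nu+\frac i2\mu)$. The other cases are identical.
\end{proof}

We now separate the contributions of the different weights. For $\alpha,\beta\in\mathcal R$ define polynomials in $\nu$ by
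$$
c_\beta(\nu)=(\beta+i\nu,\beta+i\nu)-|\rho|^2,\qquad d_\alpha=\prod_{\beta\ne\alpha}(c_\alpha-c_\beta),\qquad\prod_{\beta\ne\alpha}(c-c_\beta)=\sum_lc^l\,p_{\alpha l}.
$$
Fix $k\in[1,n]$. For a Schwartz function $m$ on $\fa$, not necessarily $W$-invariant, consider the column of operators
$$
X_\alpha[m]=\Bigl(\sum_lC^lA_k^a\,(p_{\alpha l}m)^W(\bnu)\Bigr)_a.
$$
It maps $\HH$ to distribution vectors. If $g$ is $W$-invariant, then $X_\alpha[m]g(\bnu)=X_\alpha[mg]$.

\begin{lemma}\label{Xalpha}
(i) The norm of $D^{-1}X_\alpha[m]$ is bounded by a Schwartz seminorm of $m$.

(ii) If $m$ has compact support on which no $d_\alpha$ vanishes, then $A_k\,m^W(\bnu)=\sum_\alpha X_\alpha[m/d_\alpha]$.

(iii) If $m$ is a Paley--Wiener function and $v\in\HH$ is smooth, then
$$
\norm{X_\alpha[m]v}\le|W|\,\sup_{\nu\in\fa}\bigl|(d_\alpha m)(\nu+\tfrac i2\alpha)\bigr|\cdot\norm{A_kv}.
$$
\end{lemma}

\begin{proof}
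(i) Commuting $C$ to the right, we get
\begin{equation}\label{reorder}
C^lA_k^a=\sum_{a'}A_k^{a'}E_l^{aa'},
\end{equation}
where the $E_l^{aa'}$ are fixed elements of the enveloping algebra of the diagonal $G$. On $K$-invariant vectors they are bounded by a power of $H_0$, and $D^{-1}A_k^{a'}$ is bounded.

(ii) This is the Lagrange interpolation identity $\sum_\alpha d_\alpha^{-1}\prod_{\beta\ne\alpha}(c-c_\beta)=1$.

(iii) Put $\nu'=\nu+\frac i2\mu$. By Lemma \ref{shift}, $X_\alpha[m]v$ is obtained from $A_kv$ by the multiplier
$$
\sum_{w\in W}m(w\nu')\prod_{\beta\ne\alpha}\bigl(C-c_\beta(w\nu')\bigr).
$$
Since $\frac\mu2+i\nu=\mu+i\nu'$, the operator $C$ acts on $\pi_{\mu,\nu}$ by $c_{w\mu}(w\nu')$. So only the terms with $w\mu=\alpha$ survive, and they equal $(d_\alpha m)(w\nu+\frac i2\alpha)$.
\end{proof}

\subsection{Smoothness of the free evolution}
Let $\fa^\circ$ be the set of $\nu$ with $\hbar(\alpha-\beta,\nu)\notin\mathbb Z$ for all distinct $\alpha,\beta\in\mathcal R$. It is the preimage under $s$ of an open set $T^\circ\subset T$ of full measure. On $\fa^\circ$ we have $d_\alpha\ne0$, and $k+\hbar(\alpha,\nu)\ne0$ for all $k\ge1$.

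\begin{proposition}\label{kato}
Let $f\in C_c^\infty(\fa^\circ)$ be $W$-invariant. Then for all $\varphi\in\HH$
$$
\int_{\tau_0}^\infty\norm{D^{-1}\bA\,e^{i\hbar\tau H_0}f(\bnu)\varphi}^2d\tau\lesssim\norm\varphi^2.
$$
\end{proposition}

\begin{proof}
We treat $A_k$; the case of $\bar A_k$ is symmetric. By a partition of unity and Lemma \ref{Xalpha}(ii), it suffices to prove the estimate for
$$
\mathsf B(\tau)=D^{-1}X_\alpha[m]\,e^{i\hbar\tau H_0},
$$
where $m$ is supported in a ball of small radius $\delta$ around a point $\nu_0\in\fa^\circ$. By the $TT^*$ argument and Schur's test, it is enough to show that
\begin{equation}\label{TT}
\norm{\mathsf B(\tau)\mathsf B(\tau')^*}\lesssim(1+|\sigma|)^{-2},\qquad\sigma=\tau-\tau'.
\end{equation}
The left side is bounded and is symmetric in $\tau,\tau'$. So we may assume that $|\sigma|\ge1$ and that $\sigma$ has the sign of $k+\hbar(\alpha,\nu_0)$.

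First we rewrite the adjoint. Choose $h\in C_c^\infty(K\backslash G/K)$ with $\widehat h\ne0$ on the ball. Take the adjoint of \eqref{reorder} and insert $\widehat h(\bnu)^{-1}\Pi(h)$ after the multipliers. Each operator $\Pi(h)(E_l^{aa'})^*$ is the action of a left $K$-invariant function in $C_c^\infty(G)$. Thus at time $\tau'$
$$
(D^{-1}X_\alpha[m])^*=\sum_lg_l(\bnu)Y_l.
$$
Here the $g_l\in C_c^\infty(\fa)$ are $W$-invariant. Each entry of $Y_l$ is a sum of operators $\Pi(h')\bar A_k^aD^{-1}$, with fixed left $K$-invariant functions $h'\in C_c^\infty(G)$.

The operators $Y_l$ are uniformly bounded and take smooth vectors to smooth vectors of $\HH$. Moreover, $\norm{A_k\Pi(h')y}\lesssim\norm{A_ky}$. So Lemma \ref{comm} with exponent $\frac12$ shows that the operators $A_k(\tau')Y_l$ are uniformly bounded too.

Now
$$
\mathsf B(\tau)\mathsf B(\tau')^*=\sum_lD^{-1}X_\alpha\bigl[mg_l\,e^{i\hbar\sigma(|\nu|^2+|\rho|^2)}\bigr]\,Y_l,
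$$
where $D$ and $X_\alpha$ are taken at time $\tau$. Split the function in brackets as in Lemma \ref{split}. By Lemma \ref{Xalpha}(i), the remainder contributes $O(|\sigma|^{-2})$. For the Paley--Wiener part use Lemma \ref{Xalpha}(iii) and the equality $A_k(\tau)=e^{-k\sigma}A_k(\tau')$. Its contribution is
$$
\lesssim\exp\bigl(-\sigma(k+\hbar(\alpha,\nu_0))+c\delta|\sigma|\bigr),
$$
which decays exponentially when $\delta$ is small. This proves \eqref{TT}.
\end{proof}

\subsection{The wave operator}\label{wave}

\begin{proposition}\label{waveop}
For every $t$ and every $\xi\in Q$, the limit
$$
\LL(t)\xi:=\lim_{\tau\to\infty}e^{-i\hbar\tau H_0}\psi_\xi(\tau,t)
$$
exists in the mean. The operator $\LL(t):Q\to\HH$ is an isometry, and $\LL(t)g(\mathbf s)=g(s(\bnu))\LL(t)$ for $g\in C(T/W)$.
\end{proposition}

\begin{proof}
We may assume that $\xi$ is regular. Write $\psi=\psi_\xi$ and $D_0=1+H_0/\Lambda$. Let $f$ be real and as in Proposition \ref{kato}. Consider
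$$
y(\tau)=f(\bnu)D_0\,e^{-i\hbar\tau H_0}D^{-1}\psi(\tau).
$$
For $\varphi\in\HH$ put $\varphi_\tau=e^{i\hbar\tau H_0}D_0f(\bnu)\varphi$. Then
$$
(y'(\tau),\varphi)=i\hbar\bigl((H-H_0)D^{-1}\psi,\varphi_\tau\bigr)-\Lambda^{-1}\bigl((\partial_\tau H)D^{-1}\psi,D^{-1}\varphi_\tau\bigr).
$$
By \eqref{shapes} and Lemma \ref{comm}, both terms are $\lesssim\norm{\bA\psi}\,\norm{D^{-1}\bA\varphi_\tau}$. So Proposition \ref{kato} gives
$$
\norm{y(\tau_2)-y(\tau_1)}^2\lesssim\int_{\tau_1}^{\tau_2}\norm{\bA\psi}^2d\tau,
$$
and $y(\tau)$ converges by Proposition \ref{energy}(i). Lemma \ref{comm} also gives
\begin{equation}\label{DD}
\norm{\psi-D_0D^{-1}\psi}=\Lambda^{-1}\norm{(H-H_0)D^{-1}\psi}\lesssim\norm{\bA\psi}.
\end{equation}
Hence $f(\bnu)e^{-i\hbar\tau H_0}\psi$ converges in the mean.

It remains to remove $f$. Let $\epsilon>0$. By Lemma \ref{ac}, there is a smooth $W$-invariant function $g:T\to[0,1]$, supported in $T^\circ$, with $\norm{\xi-g(\mathbf s)\xi}<\epsilon$. Since $(H_0\psi,\psi)$ is bounded, there is a radial cutoff function $f_0$ with $\norm{\psi-f_0(\bnu)\psi}<\epsilon$ for all $\tau$. Take $f(\nu)=f_0(\nu)g(s(\nu))$. By Proposition \ref{loop}, $\psi-f(\bnu)\psi$ is the sum of a vector of norm at most $2\epsilon$ and a vector tending to zero in the mean. So the limit exists.

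It is isometric because transport is unitary. The last statement follows from Proposition \ref{loop}.
\end{proof}

\subsection{The image of the wave operator}\label{image}

\begin{lemma}\label{slow}
Let $f\in C_c^\infty(W\Alc)$ be $W$-invariant. There are $W$-invariant Paley--Wiener functions $f_\tau$ and a number $\epsilon>0$ such that for every smooth $v\in\HH$ the vectors $\varphi_\tau=f_\tau(\bnu)v$ satisfy
$$
\varphi_\tau-e^{i\hbar\tau H_0}f(\bnu)v=O(\tau^{-2}),\qquad(\partial_\tau-i\hbar H_0)\varphi_\tau=O(\tau^{-2}),\qquad\bJ\varphi_\tau=O(e^{-\epsilon\tau}).
$$
Moreover, $(H\varphi_\tau,\varphi_\tau)$ is bounded.
\end{lemma}

\begin{proof}
Write $f$ as a sum of functions $m^W$, with each $m$ supported in a ball of small radius $\delta$ around a point $\nu_0\in\Alc$. Let $f_\tau$ be the sum of the functions $(m_\tau')^W$ from Lemma \ref{split}. We have $\hbar|(\alpha,\nu_0)|+c\delta<1$ for all $\alpha\in\mathcal R$. So the third estimate follows from Lemma \ref{shift} and the factor $e^{-\tau}$ in $\bJ$. The other statements then follow from Lemma \ref{split} and \eqref{shapes}.
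\end{proof}

\begin{lemma}\label{inj}
Take $k=1$, $\tau=\tau_0$ and $\alpha=-\theta$. Let $O\subset\fa_+\cap\fa^\circ$ be a ball, and let $\varphi=\int\varphi_\nu\,d\nu\in\HH$. If $X_\alpha[m]\varphi=0$ for all $m\in C_c^\infty(O)$, then $\varphi_\nu=0$ for almost all $\nu\in O$.
\end{lemma}

\begin{proof}
The half-density $\varphi_\nu$ on $(U\times\BB)/G$ is the kernel of a $G$-map $\mathsf T:\pi_\nu\to L^2_{\rm loc}(U)$. On $U$, the function $\varphi$ is the integral of the functions $\mathsf Tv_\nu$ against the Plancherel measure. Since $m$ is arbitrary, for almost all $\nu\in O$ we have
$$
\prod_{\beta\ne\alpha}(C-c_\beta(\nu))\,A_1^a\,\mathsf Tv_\nu=0
$$
as distributions on $U$. Fix such a $\nu$.

The transpose of $\mathsf T$ maps test functions continuously to smooth vectors. So $\mathsf T$ extends continuously to a map from $\pi_\nu^{-\infty}$ to distributions on $U$. Put $A_1(X)=\sum_ju_jJ_j(X)$, and consider the $G$-map
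$$
\mathsf S(X\otimes v)=A_1(X)\mathsf Tv
$$
on $\g\otimes\pi_\nu^{-\infty}$. The map $\mathsf S\circ\prod_{\beta\ne\alpha}(C-c_\beta(\nu))$ vanishes on $\g\otimes v_\nu$. This subspace generates a dense submodule, so the map is zero.

Choose $w\in W$ with $w\alpha=\theta$. Among the realizations of $\pi_\nu$ on $\BB$, choose the one in which the delta function $\delta_B$ at the base point has holomorphic highest weight $iw\nu-\rho$. Let $e_\theta$ be a highest root vector. Then $e_\theta\otimes\delta_B$ is a highest weight vector on which $C$ acts by $c_\alpha(\nu)$. Since $d_\alpha(\nu)\ne0$, we obtain
\begin{equation}\label{dbar}
A_1(e_\theta)\phi=0,\qquad\phi:=\mathsf T\delta_B.
\end{equation}
Here $\phi$ is the kernel of $\mathsf T$ in this realization, viewed as a square integrable twisted half-density on $U/B$.

Identify the open cell of $\BB^n$ with $N^n$. Then $\phi$ is a function on a Zariski open subset of $N\backslash N^n\cong N^{n-1}$. The measure $|\phi|^2$ is $T_\C$-invariant and has finite mass modulo $T_\C$. Since $e_\theta$ is central in $\operatorname{Lie}N$, the group $\C$ acts on $N\backslash N^n$ by
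$$
\zeta\cdot(g_1,\dots,g_n)=(e^{\zeta u_1e_\theta}g_1,\dots,e^{\zeta u_ne_\theta}g_n).
$$
This action is free and preserves Haar measure. Equation \eqref{dbar} says that $\phi$ is antiholomorphic along its orbits.

Since $n\ge3$, there is a nonzero vector $(b_j)$ with $\sum b_j=\sum b_ju_j=0$. For a simple root $\gamma$ let $\ell_\gamma:N\to\C$ be the corresponding homomorphism, and put $y_\gamma=\sum_jb_j\ell_\gamma(g_j)$. These functions are invariant under $N$ and $\C$, and $T_\C$ multiplies $y_\gamma$ by $\gamma$. So $\phi$ is square integrable on the $\C$-stable set where $1\le|y_\gamma|\le2$ for all $\gamma$.

On almost every orbit in this set, $\phi$ is therefore a square integrable antiholomorphic function on the complement of a finite subset of $\C$. Such a function is zero. By $T_\C$-equivariance $\phi=0$, so $\varphi_\nu=0$.
\end{proof}

\begin{proposition}\label{onto}
The image of $\LL(t)$ is $\HH^{\rm alc}$.
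\end{proposition}

\begin{proof}
Let $f,v,\varphi_\tau$ be as in Lemma \ref{slow}. For large $\tau_1$ choose $\xi$ with $\psi_\xi(\tau_1)=\varphi_{\tau_1}$. By Proposition \ref{energy}(i), $\norm{\bA\psi_\xi}$ is bounded for $\tau\ge\tau_1$, uniformly in $\tau_1$. Hence
$$
\partial_\tau(\psi_\xi,\varphi_\tau)=i\hbar(b\bA\psi_\xi,\bA\varphi_\tau)+O(\tau^{-2})=O(\tau^{-2}).
$$
So as $\tau_1\to\infty$, both $(\LL(t)\xi,f(\bnu)v)$ and $\norm{\LL(t)\xi}^2$ tend to $\norm{f(\bnu)v}^2$. Thus $f(\bnu)v$ lies in the closed image of $\LL(t)$. Such vectors are dense in $\HH^{\rm alc}$.

Conversely, let $\xi$ be regular, and let $\nu_0\in\fa_+\cap\fa^\circ$ satisfy $\hbar(\theta,\nu_0)>1$. Let $m$ be supported in the ball of small radius $\delta$ around $\nu_0$. Take $X_{-\theta}$ and $D$ at time $\tau_0$, with $k=1$. We have $A_1(\tau_0)=e^{\tau-\tau_0}A_1(\tau)$. So Lemmas \ref{Xalpha} and \ref{split} give
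$$
\norm{D^{-1}X_{-\theta}[m]\,e^{-i\hbar\tau H_0}\psi_\xi(\tau)}\lesssim\tau^{-2}+e^{\tau(1-\hbar(\theta,\nu_0)+c\delta)}\norm{A_1(\tau)\psi_\xi(\tau)},
$$
which tends to zero. Hence $X_{-\theta}[m]\LL(t)\xi=0$. By Lemma \ref{inj}, the components of $\LL(t)\xi$ vanish almost everywhere outside $\Alc$.
\end{proof}

\section{The correspondence on $\mathbb P^1$}\label{sphere}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $G$ be a simply connected complex simple group, $\hbar>0$, $n\ge3$ and $\nu_1,\dots,\nu_n\in\fa$. The unitary operators $\LL(t):Q\to\HH^{\rm alc}$ have the following properties.

(i) For every $\xi\in Q$, the function $\LL(t)\xi$ is a solution of the KZ equations.

(ii) Every solution on a connected open set has this form. In particular, each initial value in $\HH^{\rm alc}$ determines a unique solution on the universal cover of $\Conf_n(\C)$, and the norm of this solution is constant.

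(iii) The monodromy of the pure braid group corresponds to its $R$-matrix representation on $Q$.\footnote{The same holds for arbitrary braids, if the tensor factors are permuted accordingly.}

(iv) $\LL(t)\Theta_V=\chi_V(s(\bnu))\LL(t)$ for all $V$.
\end{theorem}

\begin{proof}
(i) We may assume that $\xi$ is regular. Let $f,v,\varphi_\tau$ be as in Lemma \ref{slow}. The operator $f_\tau(\bnu)$ does not depend on $t$ and commutes with $\omega$. So by \eqref{eta} and \eqref{shapes}
$$
d_t(\psi_\xi,\varphi_\tau)=i\hbar(\psi_\xi,f_\tau(\bnu)\omega v)+O(\norm{\bA\psi_\xi}\,\norm{\bJ\varphi_\tau}).
$$
The error tends to zero locally uniformly in $t$. Integrate along a path from $t$ to $t'$, average over $[\tau,\tau+1]$, and let $\tau\to\infty$. Then let $f$ increase to $1$ on $\Alc$. We get
$$
(\LL(t')\xi,v)-(\LL(t)\xi,v)=i\hbar\int_t^{t'}(\LL\xi,\omega v).
$$
Thus $\LL(t)\xi$ is weakly continuous. Its norm is constant, so it is continuous, and (i) follows.

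(ii) Let $\Psi$ be a solution near the closure of a small ball $O$, and let $\xi$ be regular. It suffices to show that $(\LL(t)\xi,\Psi(t))$ is constant on $O$.

Paley--Wiener multipliers preserve smooth vectors and commute with $\omega$, so they preserve solutions. By uniform approximation, so do all continuous multipliers with compact support. Let $f$ be real and as in Proposition \ref{kato}. Then $\varphi_\tau(t)=e^{i\hbar\tau H_0}D_0f(\bnu)\Psi(t)$ is a solution for each $\tau$. Put
$$
I(\tau,t)=(D^{-1}\psi_\xi,\varphi_\tau).
$$
This function is bounded. By \eqref{DD} it tends in the mean to $I_\infty(t)=(\LL(t)\xi,f(\bnu)\Psi(t))$.

Since $D^{-1}$ commutes with $\eta$, the terms containing $\omega$ cancel in $d_tI$, and
$$
d_tI=-i\hbar\bigl((d_tL)D^{-1}\psi_\xi,\varphi_\tau\bigr)-\Lambda^{-1}\bigl((d_tH)D^{-1}\psi_\xi,D^{-1}\varphi_\tau\bigr).
$$
By \eqref{shapes} and Lemma \ref{comm}, $|d_tI|\lesssim\norm{\bJ\psi_\xi}\,\norm{D^{-1}\bA\varphi_\tau}$. Consider the logarithmic average
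$$
I_R(t)=\frac1{\log R}\int_R^{R^2}I(\tau,t)\,\frac{d\tau}\tau.
$$
The Cauchy--Schwarz inequality, Proposition \ref{energy}(ii) and Proposition \ref{kato} give
$$
\Bigl(\int_O|dI_R|\Bigr)^2\lesssim\int_R^{R^2}\frac{\tau\,d\tau}{\tau^2\log^2R}=\frac1{\log R}.
$$
Also $I_R\to I_\infty$ pointwise and boundedly. So the continuous function $I_\infty$ has zero derivative as a distribution, and is constant. Now let $f$ increase to $1$ on $\fa^\circ$.

(iii) The operator $e^{-i\hbar\tau H_0}$ does not depend on $t$, and the phase removed in Subsection \ref{energysec} is single-valued. The map $t\mapsto z$ preserves braids. So (iii) follows from Theorem \ref{halfDK}(ii) and Proposition \ref{princ}.

(iv) This is part of Proposition \ref{waveop}.
\end{proof}

By Lemma \ref{ac}, we have $Q=\int^\oplus_{T/W}Q_s\,ds$. The fiber $Q_s$ is the multiplicity space of $P_s$ in $P_1\otimes\dots\otimes P_n$.

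\begin{corollary}\label{fibers}
Fix a base point $t$. For almost every $\nu\in\Alc$, the monodromy of the KZ equations is a unitary representation of the pure braid group on $\HH_\nu$. It is equivalent to the $R$-matrix representation on $Q_{s(\nu)}$.
\end{corollary}

\begin{proof}
The $R$-matrices are morphisms of representations of $G_q$, so they commute with the $\Theta_V$. By Theorem \ref{main}(iv), both $\LL(t)$ and the monodromy operators decompose over $T/W$. Since the group is countable, the intertwining relations hold simultaneously on almost every fiber.
\end{proof}

\subsection{The single-valued solution and skeins}
Let ${\rm Sk}$ be the skein algebra of $\mathcal C$ on the plane with $n$ punctures. It is spanned by $\mathcal C$-labeled ribbon graphs in the complement of $n$ vertical lines, modulo the local relations of $\mathcal C$.

This algebra acts on $Q^{\rm fin}$ by the usual graphical calculus. Label the $j$-th line by $P_j^{\rm fin}$. A strand $V$ crossing it from left to right contributes $c_V$ if it passes behind the line, and $\check R^{-1}$ if it passes in front. Here $\check R$ is drawn with the left strand behind. The Reidemeister moves follow from the naturality and multiplicativity of $c$ and $\check R$. The same moves show that $\gamma a\gamma^{-1}=\gamma(a)$ on $Q^{\rm fin}$ for a pure braid $\gamma$ and $a\in{\rm Sk}$.

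Put $\xi_0=v_{s_1}\otimes\dots\otimes v_{s_n}$ and $\Psi_a(t)=\LL(t)a\xi_0$.

\begin{corollary}\label{schur}
(i) The solution $\Psi_1$ is single-valued on $\Conf_n(\C)$. For every $t$, its spectral measure in the variable $s=s(\nu)$ has density
\begin{equation}\label{index}
\sum_{V}\frac{\chi_V(s_1)\cdots\chi_V(s_n)\,\chi_V(s^{-1})}{(\dim_qV)^{n-1}}
\end{equation}
with respect to the Haar measure on conjugacy classes of $K$. The sum runs over all irreducible representations of $K$.

(ii) The solutions $\Psi_a$, $a\in{\rm Sk}$, are dense in the space of all solutions. Continuation along a pure braid $\gamma$ takes $\Psi_a$ to $\Psi_{\gamma(a)}$.
\end{corollary}

The series \eqref{index} is the partition function of $q$-deformed Yang--Mills theory on a sphere with $n+1$ punctures. Up to elementary normalization factors, it is the expression for the Schur index found in \cite{GRRY}.

\begin{proof}
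The half-braiding with the unit object is the identity, so the $R$-matrices fix $\xi_0$. This gives single-valuedness and the last statement of (ii). By (Q3) and (Q4),
$$
(\Theta_V\xi_0,\xi_0)=(\dim_qV)^{1-n}\prod_j\chi_V(s_j).
$$
So \eqref{index} follows from \eqref{density} and Theorem \ref{main}(iv).

By the proof of Lemma \ref{ac}, $P_j^{\rm fin}$ is spanned by the images of the morphisms
$$
\iota_V=(1\otimes{\rm ev})(c_V\otimes1)(1\otimes v_{s_j}\otimes1):V\otimes V^*\to P_j.
$$
By semisimplicity, $Q^{\rm fin}$ is then spanned by the vectors $(\iota_{V_1}\otimes\dots\otimes\iota_{V_n})x$, with $x$ an invariant of $\bigotimes_j(V_j\otimes V_j^*)$. Such a vector equals $a\xi_0$ for the graph $a$ with one coupon $x$ and a loop labeled $V_j$ around the $j$-th line. Indeed, a crossing in front of a line acts trivially on its invariant vector. Thus ${\rm Sk}\cdot\xi_0=Q^{\rm fin}$.
\end{proof}

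\section{Appendix: auxiliary results}

\subsection{Propagators}
Let $E$ be a unitary representation of a connected Lie group $\Gamma$. An operator $\Delta=1-\sum X_l^2$ is called {\bf elliptic} if the $X_l$ span $\operatorname{Lie}\Gamma$. By the standard theory of such operators \cite{Ne}, the powers of $\Delta$ are essentially self-adjoint on smooth vectors, and the intersection of their domains is the space of smooth vectors. Moreover, $\norm{\Delta^ky}$ is equivalent to the Sobolev norm of order $2k$, uniformly on compact families of elliptic operators.

\begin{lemma}\label{propagator}
Let $a(x)$ be a smooth family of symmetric elements of order at most $2$ of the enveloping algebra. Suppose that $a(x)$ commutes with an elliptic operator $\Delta(x)$ depending smoothly on $x$. Then the equation $\psi'=ia\psi$ has a unique solution in smooth vectors for each smooth initial value. The propagator is unitary, and
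$$
\norm{\Delta(x)^k\psi(x)}\le e^{c_k|x-x'|}\norm{\Delta(x')^k\psi(x')},
$$
where $c_k$ depends only on the ellipticity and the $C^1$ bounds of $\Delta$. The solution depends smoothly on additional parameters.
\end{lemma}

\begin{proof}
The operator $a_\epsilon=a(1+\epsilon\Delta)^{-1}$ is symmetric, commutes with $\Delta$, and is bounded on every Sobolev space. For a solution of $\psi'=ia_\epsilon\psi$ we have
$$
\Bigl|\frac d{dx}\norm{\Delta^k\psi}^2\Bigr|=2\bigl|\operatorname{Re}((\Delta^k)'\psi,\Delta^k\psi)\bigr|\le2c_k\norm{\Delta^k\psi}^2.
$$
Also $\norm{\Delta^k(a-a_\epsilon)y}\le{\rm const}\cdot\epsilon\norm{\Delta^{k+2}y}$. By Duhamel's formula, these solutions converge in all Sobolev norms as $\epsilon\to0$. The limit solves the equation and satisfies the estimate.

Conservation of the norm gives uniqueness, and solving backwards gives unitarity. Smoothness in parameters follows from Duhamel's formula and the same estimates.
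\end{proof}

\subsection{Truncation of wave packets}

\begin{lemma}\label{split}
Let $m\in C_c^\infty(\fa)$ be supported in the ball of radius $\delta$ around $\nu_0$. For $|\sigma|\ge1$ there is a decomposition
$$
m(\nu)e^{i\hbar\sigma(|\nu|^2+|\rho|^2)}=m_\sigma'(\nu)+m_\sigma''(\nu)
$$
with the following properties.

(i) All Schwartz seminorms of $m_\sigma''$ and $\partial_\sigma m_\sigma''$ decay faster than any power of $|\sigma|$.

(ii) $m_\sigma'$ is a Paley--Wiener function. For every polynomial $p$ and every $\alpha\in\mathcal R$,
$$
\sup_{\nu\in\fa}\bigl|(pm_\sigma')(\nu+\tfrac i2\alpha)\bigr|\le{\rm const}\cdot\exp\bigl(-\hbar\sigma(\alpha,\nu_0)+c\delta|\sigma|\bigr),
$$
where $c$ depends only on $G$ and $\hbar$.
\end{lemma}

\begin{proof}
Write the left side as $\int_\fa g_\sigma(x)e^{i(x,\nu)}dx$. Choose a smooth function $\chi$ which equals $1$ within distance $3\hbar\delta$ of $2\hbar\nu_0$ and vanishes beyond distance $4\hbar\delta$. Define $m'_\sigma$ by replacing $g_\sigma(x)$ with $\chi(x/\sigma)g_\sigma(x)$.

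The function $g_\sigma(x)$ is an oscillatory integral over the support of $m$, and the gradient of its phase is $2\hbar\sigma\nu-x$. Where $\chi(x/\sigma)\ne1$, the length of this gradient is at least a constant times $|\sigma|+|x|$. Integration by parts gives (i).

On the support of $\chi(x/\sigma)$ we have
$$
e^{-(x,\alpha)/2}\le\exp\bigl(-\hbar\sigma(\alpha,\nu_0)+2\hbar\delta|\alpha||\sigma|\bigr).
$$
All $x$-derivatives of $g_\sigma$ are bounded, and the volume of this support grows polynomially in $|\sigma|$. This gives (ii).
\end{proof}

\end{document}
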